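# LOCAL EQUILIBRIUM AND THERMALIZATION FOR RANDOM SETS OF SOLITONS OF THE FOCUSING NONLINEAR SCHRÖDINGER EQUATION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the statistics of random $N$-soliton solutions of the focusing Nonlinear Schrödinger (fNLS) equation at distances and times of order $N$. The solitons start at prescribed positions with prescribed phases, at any density below condensation, and only their eigenvalues are random. We prove that around every macroscopic point with nonzero time the wave field converges in distribution to a stationary random solution of the fNLS equation. This solution is built explicitly from a conditioned Poisson process. It depends on the initial data only through the local value of the solution of the soliton kinetic equation, and the limits at distinct points are independent.

We also prove that a homogeneous infinite train of solitons converges in distribution to such a gas as $t\to\infty$. Finally, we identify the local statistics of the ensemble of Girotti, Grava, McLaughlin and Najnudel at large macroscopic times.

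## 1. Introduction

This paper concerns the focusing Nonlinear Schrödinger (fNLS) equation

$$i\psi_t+\tfrac12\psi_{xx}+|\psi|^2\psi=0,\qquad (x,t)\in\mathbb R^2. \tag{1.1}$$

We show that a dense random collection of its solitons *relaxes to local equilibrium*, and we compute the equilibrium.

The kinetic theory of solitons was proposed by Zakharov [27] and extended to dense fNLS gases by El and Kamchatnov [10]. It describes a gas by a density of states $f(\lambda;X,T)$, where $\lambda\in\mathbb C_+$ is the eigenvalue and $(X,T)$ are macroscopic coordinates. The density is predicted to obey

$$f_T+(vf)_X=0, \tag{1.2}$$

$$v(\lambda)=-2\operatorname{Re}\lambda+\frac1{\operatorname{Im}\lambda}\int\log\left|\frac{\lambda-\bar\mu}{\lambda-\mu}\right|f(\mu)\,[v(\lambda)-v(\mu)]\,d^2\mu . \tag{1.3}$$

These equations govern averages of conserved densities. They do not give the distribution of the amplitude, the correlations, or the probability of a large wave. To predict such quantities one needs a stronger statement, the *hypothesis of local equilibrium*: near each macroscopic point, the field should be a stationary random solution of (1.1) whose law is determined by $f(\cdot\,;X,T)$ alone. The approach to such a state is a basic question in integrable turbulence [28], and it has been studied in simulations and experiments [12, 26].

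Rigorous results for random fNLS solitons have concerned other regimes. Girotti, Grava, McLaughlin and Najnudel [15] take i.i.d. eigenvalues and norming constants of size $1/N$. They prove that on compact sets of $(x,t)$ the solution has a deterministic limit with Gaussian fluctuations of size $N^{-1/2}$, and they name a statistical theory on large scales of space and time as the eventual goal. Synchronized random solitons are analyzed in [14], deterministic gases and condensates in [4, 13, 16], and a random Toda condensate in [23].

On the hydrodynamic scale, the analogue of (1.2)–(1.3) is known for hard rods [5] and the Box-Ball System [6]. Building on [1], Aggarwal and Nicoletti [2] recently derived it for the conserved densities of the Toda lattice, at small positive density. For the KdV equation, Doyon [7] defined soliton positions that reproduce the conserved densities under density conditions. To our knowledge, local equilibrium has not been proved for a soliton gas of (1.1).

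We prove it at every density below condensation and at every macroscopic point with $T\ne0$ (Theorem 2.4). No time average is taken. The initial positions and phases are deterministic, so that the solitons may start equally spaced and in phase. We also prove convergence to equilibrium for an infinite train (Theorem 2.6), and we treat the ensemble of [15] (Theorem 2.7).

Following Lax and Levermore [22], we single out the largest diagonal term of the tau function. We then expand around that term, as is done for KdV in [7]. The expansion attaches an effective position and phase to each soliton. Moving one eigenvalue by $O(1/N)$ changes its own effective parameters by $O(1)$ and leaves all others almost fixed, and this forces the limit to be a conditioned Poisson process. The mechanism is classical for free particles [21]. In a dense gas one must also control rearrangements of the largest term, and exclude the possibility that the interaction cancels the dependence of the velocity on the eigenvalue. A nodal domain argument shows that this cancellation never occurs below condensation.

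## 2. Statement of results

We write $\eta=\operatorname{Im}\lambda$, $\eta_j=\operatorname{Im}\lambda_j$, and

$$\theta(\lambda;x,t)=2i\lambda x+2i\lambda^2t,\qquad b(\lambda,\mu)=\frac{\lambda-\mu}{\lambda-\bar\mu},\qquad G(\lambda,\mu)=-\log|b(\lambda,\mu)| .$$

Thus $G$ is the Green function of $\mathbb C_+$. It is a strictly positive definite kernel, and $-\Delta_\lambda G=2\pi\delta_\mu$. We denote by $G\nu$ the potential of a measure or density $\nu$.

Given distinct $\lambda_1,\dots,\lambda_N\in\mathbb C_+$ and nonzero norming constants $c_j$, let $\boldsymbol M(z)$ be the rational $2\times2$ matrix with $\boldsymbol M(\infty)=\boldsymbol I$ and simple poles satisfying

$$\operatorname*{res}_{\lambda_j}\boldsymbol M=\lim_{z\to\lambda_j}\boldsymbol M\begin{pmatrix}0&0\\ C_j&0\end{pmatrix},\qquad \operatorname*{res}_{\bar\lambda_j}\boldsymbol M=\lim_{z\to\bar\lambda_j}\boldsymbol M\begin{pmatrix}0&-\overline{C_j}\\0&0\end{pmatrix}, \tag{2.1}$$

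where $C_j=c_je^{\theta(\lambda_j;x,t)}$. The $N$-soliton solution of (1.1) is $\psi_N=2i\lim_{z\to\infty}z\boldsymbol M_{12}(z)$; see [29, 15].

### 2.1. Random soliton trains

Let $\mathcal D$ be a bounded open set with $\overline{\mathcal D}\subset\mathbb C_+$ and boundary of zero area, and let $I$ be a compact interval. A *random train* is specified as follows.

- The positions $x_j=Na_j$, with $a_1\le\dots\le a_N$ in $I$, and the phases $\varphi_j\in\mathbb R$ are deterministic and may depend on $N$. The measures $N^{-1}\sum_j\delta_{a_j}$ converge to a measure $\alpha$ with a bounded, piecewise continuous density $\alpha'$.
- The eigenvalues are independent, and $\lambda_j$ has density $\rho(\cdot,a_j)$ on $\mathcal D$. The function $\rho$ is continuous on $\overline{\mathcal D}\times I$ and positive on $\mathcal D\times I$.
- The norming constants are

$$c_j=2i\eta_j\,e^{i\varphi_j-2i\lambda_jx_j}\prod_{k>j}b(\lambda_j,\lambda_k)^{-2}. \tag{2.2}$$

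The product in (2.2) compensates the shifts caused by the other solitons. When the $x_j$ are far apart, $\psi_N(x,0)$ is close to the sum of the solitons $-2\eta_j\operatorname{sech}(2\eta_j(x-x_j))\,e^{-i\varphi_j-2i(x-x_j)\operatorname{Re}\lambda_j}$.

The initial density of states is $f_0(\lambda,a)=\alpha'(a)\rho(\lambda,a)$, extended by zero outside $\mathcal D\times I$. We call the train *subcritical* if

$$g_0(\lambda,a):=\eta-\int G(\lambda,\mu)f_0(\mu,a)\,d^2\mu\quad\text{satisfies}\quad\inf_{\overline{\mathcal D}\times I}g_0>0 . \tag{2.3}$$

In the spectral theory of El and Tovbis [11], every gas has $g_0\ge0$, and $g_0=0$ defines a condensate. Thus (2.3) allows every density strictly below condensation.

### 2.2. The equilibrium gas

Fix a closed rectangle $K\subset\mathbb C_+$ containing $\overline{\mathcal D}$ in its interior. A *point* is a triple $p=(\lambda_p,s_p,W_p)$ with

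$$\lambda_p\in K,\qquad s_p=\pm1,\qquad W_p=h_p+i\phi_p\in\mathbb C/2\pi i\mathbb Z,\qquad h_p\ge0 .$$

It represents a soliton to the right ($s_p=1$) or left ($s_p=-1$) of an observer, at effective distance $h_p$.

For $L\geq1$, let $\Omega_L$ be the set of configurations $\omega$ of points such that

$$\#\{p:h_p<R\}\le LR^2\quad(R\ge1),\qquad|\lambda_p-\lambda_q|\ge e^{-L}(1+h_p+h_q)^{-3}\quad(p\neq q).$$

This set is compact in the vague topology. A configuration is *tempered* if it belongs to some $\Omega_L$. For finite $A\subset\omega$ put $s(A)=\sum_{p\in A}s_p$ and

$$H(A)=\sum_{p\in A}h_p+\sum_{\substack{p,q\in A\\p\ne q}}s_ps_q\,G(\lambda_p,\lambda_q), \tag{2.4}$$

where the second sum is over ordered pairs. We call $\omega$ *stable* if $H(A)>0$ for every finite nonempty $A\subset\omega$. This condition has the same form as the ground state condition of a Coulomb glass [9].

Let $\mathcal V(A)=\prod_{\{p,q\}\subset A}(\lambda_p-\lambda_q)^{2s_ps_q}$, a product over unordered pairs, and let $e_p=e^{-W_p-s_p\theta(\lambda_p;x,t)}$. For finite $A,B\subset\omega$ and $m\in\{0,-1\}$ define

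$$Z_{A,B}=\mathcal V(A)\overline{\mathcal V(B)}\prod_{p\in A}2i\eta_pe_p\prod_{q\in B}2i\eta_q\overline{e_q}\prod_{p\in A,\,q\in B}(\lambda_p-\bar\lambda_q)^{-2s_ps_q},$$

$$\tau_m[\omega](x,t)=\sum_{s(B)-s(A)=m}Z_{A,B},\qquad\Psi[\omega]=2i\,\frac{\tau_{-1}[\omega]}{\tau_0[\omega]} . \tag{2.5}$$

A finite measure $n$ on $K$ is *admissible* if it gives mass $O(\delta)$ to discs of radius $\delta$, uniformly. Let $\Pi$ be the Poisson process with intensity

$$\Lambda(dp)=n(d\lambda)\,(\delta_1+\delta_{-1})(ds)\,dh\,\frac{d\phi}{2\pi}.$$

**Theorem 2.1 (Existence of the gas).** *If $n$ is admissible, then $\Pi$ is stable with positive probability. Let $\omega$ have the law $\mathbb P_n$ of $\Pi$ conditioned to be stable. Almost surely the series (2.5) converge absolutely, $\tau_0[\omega]>0$ on $\mathbb R^2$, and $\Psi[\omega]$ is a real analytic solution of (1.1) on $\mathbb R^2$.*

**Definition 2.2.** The random solution $\Psi_n:=\Psi[\omega]$ is the *equilibrium gas with occupation measure $n$*.

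### 2.3. Local equilibrium

We solve (1.2)–(1.3) by characteristics, in the form introduced in [8]; see also [20]. The unknown $a_*(\lambda)=a_*(\lambda;X,T)$ is the initial position of the solitons with eigenvalue $\lambda$ that reach $X$ at time $T$. It is determined by

$$a_*(\lambda)=X+2T\operatorname{Re}\lambda+\frac1\eta\int G(\lambda,\mu)\int_{a_*(\mu)}^{a_*(\lambda)}f_0(\mu,a)\,da\,d^2\mu,\qquad\lambda\in\overline{\mathcal D}. \tag{2.6}$$

**Proposition 2.3.** *Under (2.3), equation (2.6) has a unique bounded solution, which is uniformly Lipschitz in $(X,T)$. For each $(X,T)$ with $T\neq0$, the functions*

$$f=f_0(\lambda,a_*)\,\partial_Xa_*,\qquad v=-\partial_Ta_*/\partial_Xa_*$$

*are defined for almost every $\lambda\in\mathcal D$ and satisfy (1.3) and $\eta-Gf>0$. They solve (1.2) weakly, with initial value $f_0$.*

Convergence in distribution of fields refers to $C^\infty(\mathbb R^2)$, with the topology of locally uniform convergence of all derivatives.

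**Theorem 2.4 (Local equilibrium).** *Consider a subcritical random train, and let $(x_N,t_N)/N\to(X,T)$ with $T\ne0$. Then $\psi_N(x_N+\cdot\,,t_N+\cdot)$ converges in distribution to $\Psi_{n(X,T)}$, where*

$$n(X,T)(d\lambda)=\frac{f(\lambda;X,T)}{2\big(\eta-Gf(\lambda;X,T)\big)}\,d^2\lambda . \tag{2.7}$$

*The limit is stationary in space and time. At finitely many distinct points $(X_i,T_i)$ with $T_i\neq0$, the convergence holds jointly and the limits are independent.*

In particular, the statistics can be read from a single realization, and the local limit carries all of the mass.

**Corollary 2.5 (Self-averaging).** *Let $T\ne0$, let $\chi\in C_c(\mathbb R)$, and let $F$ be bounded and continuous on $C^\infty(\mathbb R^2)$. Then, in probability,*

$$\int\chi(X)\,F\big(\psi_N(NX+\cdot\,,NT+\cdot)\big)\,dX\to\int\chi(X)\,\mathbb EF(\Psi_{n(X,T)})\,dX .$$

*The same holds for $F(\psi)=|\psi(0,0)|^2$, and*

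$$\mathbb E|\Psi_{n(X,T)}(0,0)|^2=4\int\eta\,f(\lambda;X,T)\,d^2\lambda .$$

Next we consider a single infinite system. Let $(x_j)_{j\in\mathbb Z}$ be nondecreasing, with $x_j/j\to\ell>0$ as $|j|\to\infty$, and let the phases $\varphi_j$ be arbitrary real numbers. Let the $\lambda_j$ be i.i.d. in $\mathcal D$, with a density $\rho$ that is continuous on $\overline{\mathcal D}$ and positive on $\mathcal D$.

**Theorem 2.6 (Thermalization).** *Put $f=\rho/\ell$ and assume $\eta-Gf>0$ on $\overline{\mathcal D}$. Almost surely, the trains (2.2) formed by the solitons $|j|\le M$ converge in $C^\infty(\mathbb R^2)$, as $M\to\infty$, to a global solution $\psi$ of (1.1). As $t\to\infty$, the field $\psi(\cdot\,,t+\cdot)$ converges in distribution to $\Psi_n$, where $n$ has density $f/(2(\eta-Gf))$.*

Finally, in the ensemble of [15] the $\lambda_j$ are i.i.d. and uniform on $\mathcal D$, and $c_j=r(\lambda_j)/N$. We assume that $r$ is $C^1$ and nonvanishing near $\overline{\mathcal D}$, and that $\partial\mathcal D$ has finite length. Its deterministic behavior on compact sets gives way to a random gas whose spectrum lies on a free boundary.

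**Theorem 2.7 (The ensemble of [15] on large scales).** *There is $T_*$ such that, for $T>T_*$, the equation*

$$u(\lambda)=-2\eta\,(X+2T\operatorname{Re}\lambda)-\frac2{|\mathcal D|}\int_{\mathcal D\cap\{u>0\}}G(\lambda,\mu)\,d^2\mu$$

*has a unique solution, which has no critical points in $\overline{\mathcal D}$. For each such $T$ and all $X$ outside a countable set, $\psi_N(x_N+\cdot\,,t_N+\cdot)$ converges in distribution to $\Psi_n$ whenever $(x_N,t_N)/N\to(X,T)$. Here $n$ is arc length on $\{u=0\}\cap\mathcal D$ divided by $|\mathcal D|\,|\nabla u|$.*

*Remark* 2.8. The results concern pure soliton data whose eigenvalues have a planar density and stay away from the real axis. Radiation and condensates are not covered.

**Outline of the paper.** In Section 3 we construct the gas and characterize its law. In Section 4 we solve a macroscopic variational problem and prove that it is nondegenerate. In Section 5 we count the solitons close to an observer. Theorems 2.4 and 2.7 and Corollary 2.5 are proved in Section 6, and Theorem 2.6 in Section 7. Appendix A contains the algebra of the tau functions.

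## 3. Solutions with infinitely many solitons: proof of Theorem 2.1

We start from an exact formula, in which negative values of $h_p$ are allowed. Given $N$-soliton data, a point $(x_0,t_0)$ and a set $S\subset\{1,\dots,N\}$, put $s_j=1$ for $j\in S$ and $s_j=-1$ otherwise, and let

$$e^{U_j}=\frac{c_je^{\theta(\lambda_j;x_0,t_0)}}{2i\eta_j}\prod_{k\in S\setminus\{j\}}b(\lambda_j,\lambda_k)^2,\qquad\omega^S=\{(\lambda_j,s_j,s_jU_j)\}_{j=1}^N. \tag{3.1}$$

Every finite configuration with distinct eigenvalues has this form.

**Lemma 3.1.** *For every $S$ we have $\tau_0[\omega^S]>0$ on $\mathbb R^2$ and $\psi_N(x_0+\cdot\,,t_0+\cdot)=\Psi[\omega^S]$. If $A=S\triangle S'$, then*

$$\tau_m[\omega^S]=Z_{A,A}[\omega^S]\,\tau_m[\omega^{S'}]. \tag{3.2}$$

*Moreover, $\tau_0=\tau_0[\omega^S]$ and $\Psi=\Psi[\omega^S]$ satisfy*

$$\partial_x^2\log\tau_0=|\Psi|^2,\qquad\partial_t^2\log\tau_0=|\Psi_x|^2-\tfrac12|\Psi|^4-\tfrac14\partial_x^2|\Psi|^2 . \tag{3.3}$$

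The proof is in Appendix A.

Let $\varepsilon_0=\min(1,\operatorname{dist}(K,\mathbb R))$. For $0<\varepsilon\le\varepsilon_0$, let $G_\varepsilon$ be the convolution of $G$ in both variables with a smooth radial mollifier of radius $\varepsilon/2$. On $K\times K$ it is smooth, nonnegative and positive semidefinite. It equals $G$ when $|\lambda-\mu|\ge\varepsilon$, and

$$G_\varepsilon(\lambda,\lambda)\le C+\log\frac1\varepsilon,\qquad G_\varepsilon+|\nabla G_\varepsilon|\le\frac C{\max(|\lambda-\mu|,\varepsilon)} . \tag{3.4}$$

Put $G_0=G$, and let $H_\varepsilon$ denote (2.4) with $G_\varepsilon$ in place of $G$.

**Lemma 3.2.** *For $0<\beta<1$, $0\le\varepsilon\le\varepsilon_0$, $\omega\in\Omega_L$ and finite $A\subset\omega$,*

$$H_\varepsilon(A)\ge(1-\beta)\sum_{p\in A}h_p-C_\beta L^4 .$$

*Proof.* Let $R=\max_Ah_p$ and $\delta=\min(\varepsilon_0,e^{-L}(1+2R)^{-3})$. On distinct points of $A$ the kernel $G_\varepsilon$ coincides with $G_{\max(\delta,\varepsilon)}$, which is positive semidefinite. By (3.4), the double sum in $H_\varepsilon(A)$ is at least $-|A|\,l$, where $l=C+L+3\log(1+2R)$.

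For a point with $h_p\ge2l/\beta$ we use $l\le\beta h_p/2$. There are at most $L(2l/\beta)^2$ other points, and their total contribution is at most $4Ll^3/\beta^2\le\beta R/2+C_\beta L^4$. Since $R\le\sum_Ah_p$, the lemma follows. □

**Lemma 3.3.** *The series (2.5) converge absolutely and uniformly for $\omega\in\Omega_L$ and $(x,t)$ in compact subsets of $\mathbb C^2$, with $\overline{e_q}$ continued analytically from $\mathbb R^2$. They are continuous on $\Omega_L$, and are bounded by $e^{CL^4}$ on such sets.*

*Proof.* Let $\mathcal L(\lambda,\mu)=-\log|\lambda-\bar\mu|$ and $\nu=\sum_As_p\delta_{\lambda_p}-\sum_Bs_q\delta_{\lambda_q}$. Directly from the definition,

$$|Z_{A,B}(0,0)|=e^{-H(A)-H(B)-\mathcal L(\nu,\nu)},\qquad Z_{A,A}(0,0)=e^{-2H(A)} . \tag{3.5}$$

Since $\mathcal L(\lambda,\mu)=\operatorname{Re}\int_0^\infty(e^{ik(\lambda-\bar\mu)}-e^{-k})\,dk/k$, the quadratic form $\mathcal L$ is nonnegative on measures of total mass zero. Applying this to $\nu+m\delta_i$ gives $\mathcal L(\nu,\nu)\ge-C(1+|A|+|B|)$.

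Changing $(x,t)$ within a compact set costs a factor $C^{|A|+|B|}$. Lemma 3.2 with $\beta=1/2$ therefore gives

$$|Z_{A,B}|\le e^{CL^4}\prod_{p\in A}Ce^{-h_p/2}\prod_{q\in B}Ce^{-h_q/2}.$$

As $\sum_pe^{-h_p/4}\le CL$, the whole sum is at most $e^{CL^4}$, and the terms involving a point with $h_p\ge R$ contribute at most $e^{CL^4-R/4}$. Each individual term is continuous in its points. □

**Lemma 3.4.** *Suppose that the tau functions of a sequence of finite configurations converge locally uniformly on $\mathbb C^2$ to $\tau_0,\tau_{-1}$, and that $\tau_0\not\equiv0$. Then $\tau_0>0$ on $\mathbb R^2$. Consequently the corresponding solutions converge in $C^\infty(\mathbb R^2)$ to a solution $2i\tau_{-1}/\tau_0$ of (1.1).*

*Proof.* Fix $t_0\in\mathbb R$ and write $\tau_0=(t-t_0)^k\tilde\tau$ with $\tilde\tau(\cdot,t_0)\not\equiv0$. Since $\tau_0\ge0$, the integer $k$ is even and $\tilde\tau\ge0$. By (3.3) and passage to the limit,

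$$\tilde\tau((1-\beta)x+\beta x',t)\le\tilde\tau(x,t)^{1-\beta}\,\tilde\tau(x',t)^\beta,\qquad0<\beta<1,$$

first for $t\ne t_0$ and then for $t=t_0$. One real zero of $\tilde\tau(\cdot,t_0)$ would force this function to vanish identically. Hence $\tilde\tau>0$ near the line $t=t_0$.

There the identities (3.3) hold for $t\ne t_0$. The first gives $4|\tau_{-1}|^2=\tau_0^2\,\partial_x^2\log\tilde\tau$. Thus $\tau_{-1}$ is divisible by $(t-t_0)^k$, and $\tau_{-1}/\tau_0$ is analytic across $t=t_0$. In the second identity the right side is then locally bounded, while the left side is $-k(t-t_0)^{-2}+O(1)$. Therefore $k=0$. □

**Proof of Theorem 2.1.** The expected number of pairs of points of $\Pi$ with $h\le R$ and eigenvalues within distance $\delta$ is $O(R^2\delta)$. Combining this with Poisson moment bounds and summing over dyadic $R$, we get $\mathbb P(\Pi\notin\Omega_L)=O(L^{-k})$ for every $k$.

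Write $\omega_{<R}$ and $\omega_{\ge R}$ for the parts of a configuration with $h<R$ and $h\ge R$. By Lemma 3.2, $\Pi_{\ge R}$ is stable with positive probability when $R$ is large. Independently, $\Pi_{<R}$ is empty with positive probability. Thus $\mathbb P_n$ is well defined. By Lemmas 3.3 and 3.4, applied to the truncations $\omega_{<R}$, it remains to show that $\tau_0[\omega](0,0)>0$ almost surely.

For a finite configuration, $\tau_0(0,0)$ is a Hermitian form in $(1,z)$, where $z=e^{-W_p}$. It is positive for all $z\ne0$ by Lemma 3.1, so its logarithm is subharmonic in $z$. Its value at $z=0$ is the tau function with $p$ removed. Averaging over one phase at a time shows that the mean of $\log\tau_0(0,0)$ over all phases is nonnegative.

Under $\mathbb P_n$ the phases are independent and uniform given the other coordinates. The upper bound in Lemma 3.3 and Fatou's lemma give

$$\mathbb E\log\tau_0[\omega](0,0)\ge0 .$$

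The positive part of $\log\tau_0[\omega](0,0)$ is at most $CL^4$ on $\Omega_L$. Hence this random variable is integrable, and in particular finite. □

We will recognize $\mathbb P_n$ through an equation of Georgii–Nguyen–Zessin type [25].

**Lemma 3.5.** *Let $n$ be admissible, let $\omega$ be almost surely tempered and stable, and let $\zeta$ be another random variable. Suppose that, for all measurable $F\ge0$,*

$$\mathbb E\sum_{p\in\omega}F(p,\omega\setminus p,\zeta)=\mathbb E\int F(p,\omega,\zeta)\,\mathbf 1\{\omega\cup p\text{ stable}\}\,\Lambda(dp). \tag{3.6}$$

*Then $\omega$ has law $\mathbb P_n$ and is independent of $\zeta$.*

*Proof.* Subsets of stable configurations are stable, so (3.6) can be iterated to $k$-tuples of distinct points. Apply the result to $k$-tuples that exhaust $\omega_{<R}$, divide by $k!$ and sum over $k$. With $\Pi$ independent of $(\omega,\zeta)$, we obtain

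$$\mathbb E\big[F_1(\omega_{<R})F_2(\omega_{\ge R},\zeta)\big]=e^{2Rn(K)}\,\mathbb E\big[F_1(\Pi_{<R})F_2(\omega,\zeta);\ \omega_{<R}=\emptyset,\ \Pi_{<R}\cup\omega\text{ stable}\big].$$

Hence, given $(\omega_{\ge R},\zeta)$, the law of $\omega_{<R}$ is that of $\Pi_{<R}$ conditioned on the stability of $\Pi_{<R}\cup\omega_{\ge R}$.

By admissibility and the Borel–Cantelli lemma, $\Pi\cup\omega$ is almost surely tempered. By Lemma 3.2, each of its finite subsets containing a point with large enough $h$ has $H>0$. So for all large $R$, the configuration $\Pi_{<R}\cup\omega_{\ge R}$ is stable exactly when $\Pi$ is. The latter event has positive probability and does not involve $(\omega,\zeta)$. Letting $R\to\infty$ in the conditional expectation of a bounded function of $\omega_{<R_0}$, with $R_0$ fixed, proves the lemma. □

## 4. The macroscopic problem: proof of Proposition 2.3

Both ensembles of Section 2 have the form

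$$c_j=r_j(\lambda_j)\,e^{-2i\lambda_jNa_j}\prod_{k>j}b(\lambda_j,\lambda_k)^{-2\kappa}. \tag{4.1}$$

For a train, $\kappa=1$ and $r_j=2i\eta e^{i\varphi_j}$. For the ensemble of [15], $\kappa=0$, $I=\{0\}$, $\alpha=\delta_0$, $\rho=1/|\mathcal D|$ and $r_j=r/N$.

Let $\mathfrak m=\rho(\lambda,a)\,d^2\lambda\,\alpha(da)$ on $\mathcal D\times I$. The potential of a measure on this product means the potential of its $\lambda$-marginal. For measurable $\sigma:\mathcal D\times I\to[0,1]$ put

$$\mathcal E(\sigma)=\int\big(Y-G(\sigma\mathfrak m)\big)\sigma\,d\mathfrak m,$$

$$Y(\lambda,a)=2\eta\,(a-X-2T\operatorname{Re}\lambda)+2\kappa\int_{a'>a}G(\lambda,\mu)\,\mathfrak m(d\mu,da').$$

Since $G\in L^2(\mathfrak m\otimes\mathfrak m)$, the concave functional $\mathcal E$ is weakly continuous on this weakly compact set, so it has a maximizer. A function $\sigma_*$ is a maximizer if and only if, $\mathfrak m$-almost everywhere, it equals $1$ on $\{u>0\}$ and $0$ on $\{u<0\}$, where

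$$u=Y-2G(\sigma_*\mathfrak m). \tag{4.2}$$

In that case

$$\mathcal E(\sigma_*)-\mathcal E(\sigma)=\int|u|\,|\sigma-\sigma_*|\,d\mathfrak m+\int(\sigma-\sigma_*)\,G\big((\sigma-\sigma_*)\mathfrak m\big)\,d\mathfrak m . \tag{4.3}$$

By strict positivity of $G$, all maximizers give the same $u$. Both $u$ and $\nabla_\lambda u$ are continuous on $\mathbb C_+\times I$.

**Definition 4.1.** The point $(X,T)$ is *regular* if $u$ and $\nabla_\lambda u$ have no common zero in $\overline{\mathcal D}\times I$, and the measure

$$n(B)=\int\alpha(da)\int_{B\cap\overline{\mathcal D}\cap\{u(\cdot,a)=0\}}\frac{\rho(\lambda,a)}{|\nabla_\lambda u(\lambda,a)|}\,|d\lambda| \tag{4.4}$$

gives no mass to $\partial\mathcal D$.

At a regular point, the zero set of $u(\cdot,a)$ near $\overline{\mathcal D}$ is covered by a bounded number of uniformly Lipschitz graphs. Hence $n$ is admissible and $\mathfrak m\{u=0\}=0$.

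The following lemma is the reason why no smallness condition is needed. Its last part uses a nodal domain argument familiar from planar elliptic equations; see [3].

**Lemma 4.2.** *Let $0\le V\le V_0$ be supported in $\overline{\mathcal D}$, and let $\beta_0,\beta_1\in\mathbb R$. The equation*

$$w=\eta\,(\beta_0+\beta_1\operatorname{Re}\lambda)-2G(Vw) \tag{4.5}$$

*has a unique continuous solution on $\mathbb C_+$, and $(1+2GV)^{-1}$ is bounded on $C(K)$ by a constant depending only on $V_0$ and $K$.*

*If $\beta_1=0$ and $\beta_0>0$, then $w>0$. If $\beta_1\ne0$, then $w$ and $\nabla w$ have no common zero in $\mathbb C_+$.*

*Proof.* The operator $1+2V^{1/2}GV^{1/2}$ is at least $1$ on $L^2(K)$, and $G$ maps $L^2(K)$ boundedly into $C(K)$. This proves the first assertions.

We have $\Delta w=4\pi Vw$ in $\mathbb C_+$ and $w=0$ on $\mathbb R$. In particular the positive and negative parts of $w$ are subharmonic. If $\beta_1=0$ and $\beta_0>0$, the negative part tends to zero at infinity and therefore vanishes. The strong maximum principle then gives $w>0$.

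Let $\beta_1\ne0$. From $G=\frac12\log(1+4\eta\operatorname{Im}\mu/|\lambda-\mu|^2)$ we get

$$w/\eta=\beta_0+\beta_1\operatorname{Re}\lambda+O(|\lambda|^{-2}),$$

where the error has gradient $O(|\lambda|^{-3})$. Thus on every large semicircle each of the sets $\{w>0\}$ and $\{w<0\}$ is a single arc. By the maximum principle, all components of these sets are unbounded. Hence both sets are connected.

Suppose that $w$ and $\nabla w$ vanish at $\lambda_0$. The Hartman–Wintner theorem ([17]; see [18, Theorem 2.1] for bounded potentials) states that a nontrivial solution then satisfies

$$w=\operatorname{Re}\big(c(\lambda-\lambda_0)^k\big)+o(|\lambda-\lambda_0|^k)\qquad\text{for some }c\ne0,\ k\ge2 .$$

So there are four short segments issuing from $\lambda_0$ on which $w$ has signs $+,-,+,-$ in cyclic order. Joining the two positive segments within $\{w>0\}$ gives a Jordan curve through $\lambda_0$ that separates the two negative segments. This contradicts the connectedness of $\{w<0\}$. □

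If $u,u'$ are the functions (4.2) at two points $(X,T)$ and $(X',T')$, then $u-u'$ depends only on $\lambda$. We call two regular points *separated* if $\{\lambda:u=u'\}$ is a null set for both of their measures (4.4).

**Lemma 4.3.** *For a subcritical train, all points with $T\neq0$ are regular, and any two distinct such points are separated. The measure (4.4) has the density*

$$n(\lambda)=\frac{f_0(\lambda,a_*(\lambda))}{2g_0(\lambda,a_*(\lambda))}, \tag{4.6}$$

*where $a_*$ is the unique bounded solution of (2.6).*

*Proof.* Formula (4.2) defines $u$ for all $a\in\mathbb R$, and $\partial_au=2g_0$ is bounded below by a positive constant for $\lambda$ near $\overline{\mathcal D}$. So $u(\lambda,\cdot)$ has a unique zero $a_*(\lambda)$. We have $\sigma_*=\mathbf 1\{a>a_*(\lambda)\}$ and

$$u(\lambda,a)=2\eta\,(a-X-2T\operatorname{Re}\lambda)-2\int G(\lambda,\mu)\int_{a_*(\mu)}^af_0(\mu,a')\,da'\,d^2\mu . \tag{4.7}$$

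Setting $a=a_*(\lambda)$ gives (2.6). Conversely, any bounded solution of (2.6) defines a $\sigma$ that satisfies the optimality conditions. This gives uniqueness, for every $T$.

Since $u(\mu,a)=\int_{a_*(\mu)}^a2g_0(\mu,a')\,da'$, the inner integral in (4.7) equals $V(\mu)u(\mu,a)$ with $0\le V\le\sup f_0/(2g_0)$. Thus $u(\cdot,a)$ solves (4.5) with $\beta_1=-4T$. By Lemma 4.2 it has no critical zeros when $T\ne0$.

For a continuous weight $\chi(\lambda,a)$ supported near $\overline{\mathcal D}$, compute

$$\lim_{\delta\to0}\frac1{2\delta}\iint_{|u|<\delta}\chi\,d^2\lambda\,\alpha(da)$$

once by the coarea formula in $\lambda$, and once by integrating in $a$ first. The level sets of $a_*$ are curves, so $a_*(\lambda)$ is a continuity point of $\alpha'$ for almost every $\lambda$. Comparing the two computations shows that $n$ is absolutely continuous, with density (4.6). In particular $n(\partial\mathcal D)=0$.

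For two points, $w=u'-u$ equals $\int_{a_*'}^{a_*}2g_0\,da$ on $\overline{\mathcal D}$. By (4.7) it solves (4.5) with

$$\beta_0=-2(X'-X),\qquad\beta_1=-4(T'-T),\qquad V=\int_{a'_*}^{a_*}f_0\,da\Big/\int_{a_*'}^{a_*}2g_0\,da, \tag{4.8}$$

where $V$ is given by (4.6) if $a_*'=a_*$. By Lemma 4.2, the zero set of $w$ has zero area when the points are distinct. □

**Proof of Proposition 2.3.** By (4.8) and Lemma 4.2, the functions $u$ and $a_*$ are uniformly Lipschitz in $(X,T)$. At $T=0$ the solution of (2.6) is $a_*=X$.

Let $T\neq0$. As $(X',T')\to(X,T)$, the function $V$ in (4.8) converges to $n$ boundedly and almost everywhere. Hence $u$ is differentiable in $(X,T)$, with

$$-\tfrac12\partial_Xu=g:=(1+2Gn)^{-1}\eta>0,\qquad\partial_Tu=-4(1+2Gn)^{-1}(\eta\operatorname{Re}\lambda).$$

Differentiating $u(\lambda,a_*)=0$ gives $f=2ng$ and $v=\partial_Tu/(2g)$. The last display becomes

$$g=\eta-Gf,\qquad gv=-2\eta\operatorname{Re}\lambda-G(fv).$$

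These two equations give (1.3), and they show that (4.6) equals (2.7). Also, $f$ is continuous in $(X,T)$ with values in $L^2(\mathcal D)$, for $T\ne0$.

Finally, the Lipschitz function $Q=\int_{a_*}^\infty f_0\,da$ satisfies $\partial_XQ=-f$ and $\partial_TQ=vf$, and it equals $\int_X^\infty f_0\,da$ at $T=0$. This gives (1.2) with its initial condition. □

**Lemma 4.4.** *For the ensemble of [15] and sufficiently large $T$, the function $u$ has no critical points in $K$, and $(X,T)$ is regular for all but countably many $X$.*

*Proof.* The gradient of $G(\sigma\mathfrak m)$ is bounded independently of $\sigma$. So for large $T$ the derivative of $u$ in $\operatorname{Re}\lambda$ is at most $-cT$ on $K$, for every $X$.

Let $u,u'$ correspond to $X<X'$ at the same time $T$, and put $w=u-u'$ and $\|w\|=\sup_K|w|$. The two maximizers differ only on $\{|u|\le\|w\|\}$. This set meets each horizontal segment of $K$ in length at most $C\|w\|/T$. Since $G(\lambda,\mu)\le C+\big|\log|\eta-\operatorname{Im}\mu|\big|$, we get

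$$|w-2\eta(X'-X)|\le C\|w\|/T\qquad\text{on }K.$$

For large $T$ this forces $w>0$ on $K$. The curves $\{u=0\}\cap K$ are therefore disjoint for different $X$. Only countably many of them can meet $\partial\mathcal D$ in a set of positive length. □

## 5. Counting the solitons near an observer

In this section $(x_N,t_N)/N$ tends to a regular point, and $\varepsilon=N^{-3/4}$. For the ensemble of [15] we extend $\log|r|$ to a $C^1$ function on $K$. Define

$$y_j=\log\frac{|r_j(\lambda_j)|}{2\eta_j}+2\eta_j(Na_j-x_N-2t_N\operatorname{Re}\lambda_j)+2\kappa\sum_{k>j}G_\varepsilon(\lambda_j,\lambda_k),$$

$$E(S)=\sum_{j\in S}y_j-\sum_{\substack{j,k\in S\\j\ne k}}G_\varepsilon(\lambda_j,\lambda_k),\qquad u_j(S)=y_j-2\sum_{k\in S\setminus\{j\}}G_\varepsilon(\lambda_j,\lambda_k).$$

With $G$ in place of $G_\varepsilon$, and $(x_0,t_0)=(x_N,t_N)$ in (3.1), we would have $e^{2E(S)}=Z_{S,S}[\omega^\emptyset](0,0)$ and $u_j(S)=\operatorname{Re}U_j$.

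Let $S_N$ maximize $E$, with ties broken by a fixed rule. Let $\omega_N=\{p_j\}$ be obtained from $\omega^{S_N}$ by replacing $\operatorname{Re}U_j$ with $u_j(S_N)$. Then $h_j=s_ju_j(S_N)$, and

$$E(S_N)-E(S_N\triangle A)=H_\varepsilon(A)\ge0 . \tag{5.1}$$

In particular $h_j\ge0$. We also use

$$d_j=\min_{A\ni j}H_\varepsilon(A)\in[0,h_j],$$

the least cost of moving soliton $j$ to the other side of the observer.

Let $\mathcal G_N\subset K^N$ be the event that:

- the measure $N^{-1}\sum_j\delta_{(\lambda_j,a_j)}$ is within $\delta_N$ of $\mathfrak m$ in the bounded Lipschitz distance;
- for every $\delta>0$, each disc of radius $\delta$ contains at most $C(N\delta^2+\log N)$ eigenvalues.

By the law of large numbers and Chernoff's bound, we can choose $C$ and $\delta_N\to0$ so that $\mathbb P(\mathcal G_N)\to1$. Let $\mathcal G_N^k$ be the set of elements of $K^N$ that differ from an element of $\mathcal G_N$ in at most $k$ coordinates. For fixed $k$, (3.4) and a dyadic decomposition give, uniformly on $\mathcal G_N^k$ and in $\delta$,

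$$\sup_{\lambda\in K}\sum_{j:\,|\lambda_j-\lambda|\le\delta}(G_\varepsilon+|\nabla G_\varepsilon|)(\lambda,\lambda_j)\le CN\delta+o(N). \tag{5.2}$$

In particular, the same sum over any $o(N)$ indices is $o(N)$.

**Lemma 5.1.** *Fix $k$ and $C'$, and let $S_*=\{j:u(\lambda_j,a_j)>0\}$. Uniformly on $\mathcal G_N^k$, in $j$, and in sets $S$ with $E(S)\ge\max E-C'N$, we have $N^{-2}E(S)\to\max\mathcal E$, $|S\triangle S_*|=o(N)$, and*

$$u_j(S)=Nu(\lambda_j,a_j)+o(N),\qquad\nabla_{\lambda_j}u_j(S)=N\nabla_\lambda u(\lambda_j,a_j)+o(N).$$

*Proof.* Take any sequence of configurations in $\mathcal G_N^k$ and any sequence of sets $S$. Along a subsequence, $N^{-1}\sum_{j\in S}\delta_{(\lambda_j,a_j)}\to\sigma\mathfrak m$ with $0\le\sigma\le1$. By (5.2), the functions $N^{-1}\sum_{i\in S}G_\varepsilon(\cdot,\lambda_i)$ converge to $G(\sigma\mathfrak m)$ in $C^1(K)$. When $\kappa=1$ the same argument applies to the sums over $i>j$, uniformly in $j$, because $\alpha$ has no atoms. Hence $N^{-2}E(S)\to\mathcal E(\sigma)$.

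For $S=S_*$ we have $\sigma=\sigma_*$, since $\mathfrak m\{u=0\}=0$. For nearly maximal $S$ it follows that $\mathcal E(\sigma)\ge\mathcal E(\sigma_*)$, so $\sigma=\sigma_*$ by (4.3). All the assertions follow. □

Write $\mathbb E'[\,\cdot\,]=\mathbb E[\,\cdot\,;\mathcal G_N^1]$. Below, tuples are ordered and have distinct entries.

**Proposition 5.2.** *Fix $k\geq1$. For large $N$ and all $R,\delta>0$,*

$$\mathbb E'\#\{(j_1,\dots,j_k):h_{j_i}\le R\ \text{for all }i\}\le C_kR^k,\qquad\mathbb E'\#\{j:d_j\le R\}\le CR, \tag{5.3}$$

$$\mathbb E'\#\{(j,l):h_j,h_l\le R,\ |\lambda_j-\lambda_l|\le\delta\}\le CR^2\delta, \tag{5.4}$$

$$\mathbb E'\#\{(j,l):h_j\le R,\ |\lambda_j-\lambda_l|\le\delta\}\le CNR\delta^2. \tag{5.5}$$

*For fixed $R$, $s=\pm1$ and continuous $\chi\ge0$, with $n(\chi)=\int\chi\,dn$,*

$$\limsup_N\mathbb E'\sum_{(j_1,\dots,j_k)}\prod_i\chi(\lambda_{j_i})\mathbf 1\{s_{j_i}=s,\ h_{j_i}\le R\}\le(R\,n(\chi))^k, \tag{5.6}$$

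$$\liminf_N\mathbb E'\sum_j\chi(\lambda_j)\mathbf 1\{s_j=s,\ d_j\le R\}\ge R\,n(\chi). \tag{5.7}$$

*Proof.* The quantity $h_j$ jumps when $S_N$ changes. We replace it by a continuous threshold, in the spirit of the isolation lemma [24].

*Thresholds.* Fix a set $J$ of $k$ indices and a choice of signs $(s_j)_{j\in J}$. For $j\in J$, consider the sets $S$ that have the prescribed signs on $J\setminus\{j\}$, and put

$$D_j=\max_{S\ni j}E(S)-\max_{S\not\ni j}E(S).$$

If $S_N$ has the prescribed signs on $J$, then

$$0\le s_jD_j\le h_j\qquad\text{for all }j\in J. \tag{5.8}$$

When $k=1$ we have $|D_j|=d_j$, and the sign of a nonzero $D_j$ is the sign of $j$ in $S_N$.

Condition on the eigenvalues outside $J$. We may assume that they can be completed to an element of $\mathcal G_N^1$, so that every completion lies in $\mathcal G_N^{k+1}$. Changing one sign changes $E$ by $O(N)$, so Lemma 5.1 applies to the two sets that realize $D_j$. Now

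$$\nabla_{\lambda_i}E(S)=\mathbf 1\{i\in S\}\nabla_{\lambda_i}u_i(S)+2\kappa\sum_{l\in S,\ l<i}\nabla_{\lambda_i}G_\varepsilon(\lambda_i,\lambda_l).$$

The two sets differ in $o(N)$ indices, so their values of the last sum differ by $o(N)$. Also, $D_j$ lies between the values of $u_j$ at these two sets. A maximum of finitely many $C^1$ functions is Lipschitz, and almost everywhere its gradient is that of a function attaining it. Since $K^J$ is convex, we conclude that

$$D_j=N\big(u(\lambda_j,a_j)+\mathsf e_j\big), \tag{5.9}$$

where the supremum and the Lipschitz constant of $\mathsf e_j$ on $K^J$ tend to zero uniformly.

*Volume bounds.* By regularity and compactness, there are $c>0$ and finitely many open discs in $K$ covering $\overline{\mathcal D}$ with the following property. For each $a$ and each disc, either $|u(\cdot,a)|\ge c$ on the disc, or $\nabla u(\cdot,a)$ stays there within $c/10$ of a vector of length at least $c$. In the second case we call a direction *transversal* if it makes an angle at most $\pi/4$ with the line of that vector.

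For $R\ge cN/2$ the bounds (5.3)–(5.5) follow from the boundedness of the densities. For smaller $R$, only discs of the second kind can contribute. Restrict each $\lambda_j$, $j\in J$, to such a disc. Choose a transversal direction for it and freeze the orthogonal coordinate.

By (5.9), the map from the $k$ transversal coordinates to $(D_j/N)_{j\in J}$ is a diagonal map, with derivatives of modulus at least $c/2$, plus a map with Lipschitz constant $o(1)$. It is therefore injective, and its Jacobian has modulus $(1+o(1))\prod_j|\partial u(\lambda_j,a_j)|$, where $\partial$ denotes the transversal derivative. Hence

$$\mathbb P\big(s_jD_j\in[0,R]\text{ for all }j\in J\ \big|\ (\lambda_i)_{i\notin J}\big)\le C_k(R/N)^k.$$

Summing over $J$ and the signs, and using (5.8), gives (5.3).

For (5.4) we may assume that $\delta$ is so small that $\lambda_j$ and $\lambda_l$ lie in a common disc. Any two lines admit a direction within $\pi/4$ of both, so we can use the same transversal direction for the two eigenvalues. The frozen coordinates must then be within $\delta$ of each other, which gives the extra factor $\delta$.

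For (5.5), take $J=\{j,l\}$ and freeze $\lambda_l-\lambda_j$. The error $\mathsf e_j$ still has Lipschitz constant $o(1)$ as a function of $\lambda_j$. Integration over $\lambda_j$ gives $CR/N$, and integration over $\lambda_l-\lambda_j$ gives $C\delta^2$.

*Sharp constants.* For fixed $R$, the preimages just considered lie within $o(1)$ of the zero sets of the functions $u(\cdot,a_j)$. For a continuous weight $\gamma$ supported in the union of the discs, put

$$\nu_a(\gamma)=\int_{u(\cdot,a)=0}\gamma\,|\nabla u|^{-1}|d\lambda| .$$

A partition of unity and the same change of variables give

$$\int\prod_{j\in J}\gamma_j(\lambda_j)\mathbf 1\{sD_j\in[0,R]\}\,d^2\lambda_j\le\Big(\frac RN\Big)^k\Big(\prod_{j\in J}\nu_{a_j}(\gamma_j)+o(1)\Big)$$

for nonnegative weights. For $k=1$ equality holds, by the intermediate value theorem on each transversal segment. The quantity $\nu_a(\gamma)$ is continuous in $a$.

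Approximate $\chi\rho\mathbf 1_{\mathcal D}$ from above and below by continuous functions of $(\lambda,a)$, sum over $J$, and use $n(\partial\mathcal D)=0$. This gives (5.6). It also gives (5.7): with probability at least $\mathbb P(\mathcal G_N)$ the other eigenvalues can be completed to an element of $\mathcal G_N$, and then every value of $\lambda_j$ gives an element of $\mathcal G_N^1$. □

Summing (5.3) and (5.4) over dyadic $R$ and using Markov's inequality, we obtain, for every $k$ and all large $N$,

$$\mathbb P(\omega_N\notin\Omega_L,\ \mathcal G_N^1)\le C_kL^{-k}. \tag{5.10}$$

Let $\mathcal G_N^*$ be the part of $\mathcal G_N$ on which all eigenvalues are at least $N^{-2}$ apart, and no $j$ with $h_j\le N^{1/4}$ has another eigenvalue within $2\varepsilon$ of $\lambda_j$. By (5.5), $\mathbb P(\mathcal G_N^*)\to1$.

On $\mathcal G_N^*$ the regularization changes $h_j$ by $O(\log^2N)$, and only when $h_j>N^{1/4}$. Therefore

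$$\omega_N\text{ and }\omega^{S_N}\text{ agree on }\{h\le\tfrac12N^{1/4}\},\qquad\omega_N\in\Omega_L\ \Rightarrow\ \omega^{S_N}\in\Omega_{CL}. \tag{5.11}$$

## 6. Convergence to the gas: proof of Theorems 2.4 and 2.7

**Proposition 6.1.** *Consider finitely many sequences of observation points whose rescaled limits are regular and pairwise separated. Their configurations $\omega_N$ converge jointly in distribution to independent configurations with laws $\mathbb P_n$, where $n$ is given by (4.4) at each point.*

*Proof.* Let $\omega_N$ be the configuration of one observer and $\zeta_N$ the list of the others. By (5.10) we can pass to a subsequence along which $(\omega_N,\zeta_N)$ converges in distribution to some $(\omega,\zeta)$, and $\mathbb P(\omega\notin\Omega_L)=O(L^{-k})$ for every $k$. It suffices to verify the hypotheses of Lemma 3.5.

By Skorokhod's theorem we may realize the eigenvalues for all $N$ on one probability space so that, almost surely, the configurations converge, they stay in one random set $\Omega_L$, and the events $\mathcal G_N^*$ hold for all observers and all large $N$.

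For $p\in\omega$ put $d_p=\min_{A\ni p}H(A)$. By Lemma 3.2, only finitely many sets compete in this minimum, uniformly on $\Omega_L$. Hence $d_j\to d_p$ whenever $p_j\to p$, and

$$(1-\beta)h_p-C_\beta L^4\le d_p\le h_p . \tag{6.1}$$

The same bounds hold for $d_j$. By (5.3), $\mathbb P(\min_pd_p<\delta)\le C\delta$. Thus $\omega$ is almost surely stable, and so is each component of $\zeta$. By (5.6) with $k=1$, the eigenvalues of $\omega$ almost surely avoid any given $n$-null set.

*Step 1: the density of distant solitons.* Fix a sign $s$ and a continuous $\chi\ge0$, and put

$$\mathcal N_R=\sum_{p\in\omega}\chi(\lambda_p)\mathbf 1\{s_p=s,\ h_p<R\},\qquad\mathcal N_R'=\sum_{p\in\omega}\chi(\lambda_p)\mathbf 1\{s_p=s,\ d_p\le R\}.$$

From (5.6) and Fatou's lemma,

$$\mathbb E\mathcal N_R\le R\,n(\chi),\qquad\mathbb E\mathcal N_R^2\le R^2n(\chi)^2+CR .$$

By (6.1), $\mathcal N_R'\le CL(R+L^4)^2$ on $\Omega_L$, and likewise at finite $N$. Together with (5.10) this gives uniform integrability, so (5.7) yields $\mathbb E\mathcal N_R'\ge R\,n(\chi)$.

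Put $R'=R(1+\beta)/(1-\beta)$. If $\omega\in\Omega_L$ with $C_\beta L^4<\beta R$, then $\mathcal N_R'\le\mathcal N_{R'}$. The remaining configurations contribute $o(1)$ to $\mathbb E\mathcal N'_R$ as $R\to\infty$. Hence

$$R\,n(\chi)\le\mathbb E\mathcal N_R'\le\mathbb E\mathcal N_{R'}+o(1)\le R'\,n(\chi)+o(1).$$

Since $\beta$ is arbitrary, both $\mathbb E\mathcal N_R/R$ and $\mathbb E\mathcal N_R'/R$ tend to $n(\chi)$. The second moment bound gives $\mathcal N_R/R\to n(\chi)$ in $L^2$. As $\mathcal N_R\le\mathcal N_R'$, we conclude that

$$\mathcal N_R'/R\to n(\chi)\quad\text{in }L^1 . \tag{6.2}$$

*Step 2: moving one soliton.* For $z\in\mathbb C$ write $p+z=(\lambda_p,s_p,W_p+z)$. We claim that, for $F\ge0$,

$$\mathbb E\sum_{p\in\omega}F(p+z,\omega\setminus p,\zeta)\,\mathbf 1\{(\omega\setminus p)\cup(p+z)\text{ stable}\}\le\mathbb E\sum_{p\in\omega}F(p,\omega\setminus p,\zeta). \tag{6.3}$$

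The stability condition includes $h_p+\operatorname{Re}z>0$. It suffices to take $F$ bounded and continuous, and vanishing unless its first argument has a given sign $s$, bounded $h$, and eigenvalue in a compact subset of $\mathcal D$. Let $\mathcal D'\subset\mathcal D$ be a compact neighborhood of that subset.

Let $\partial_\lambda$ denote the complex derivative. By regularity there is a bounded, uniformly continuous function $\xi(\lambda,a)$ that equals $sz/(2\partial_\lambda u)$ near the zeros of $u$ in $\overline{\mathcal D}\times I$. Let $\xi_N$ be its mollification in $\lambda$ at scale $N^{-1/2}$. Let $\Theta_j$ be the map that replaces $\lambda_j$ by

$$\lambda_j+N^{-1}\xi_N(\lambda_j,a_j)$$

and fixes the other eigenvalues. It is injective with Jacobian $1+o(1)$. For $\lambda_j\in\mathcal D'$ it changes the density by a factor $1+o(1)$. With $F_j=F(p_j,\omega_N\setminus p_j,\zeta_N)$, a change of variables gives

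$$\mathbb E\Big[\sum_j\mathbf 1\{\lambda_j\in\mathcal D'\}\,F_j\circ\Theta_j;\ \mathcal G_N\Big]\le(1+o(1))\,\mathbb E'\sum_jF_j . \tag{6.4}$$

By (5.3) the sums on the right are uniformly integrable, so the right side converges to the right side of (6.3).

Now take a point $p\in\omega$ that contributes to the left side of (6.3), and indices $j=j(N)$ with $p_j\to p$. Apply $\Theta_j$, keeping the sets $S_N$ of all observers fixed for the moment. Since $\lambda_j$ is at distance at least $2\varepsilon\gg1/N$ from the other eigenvalues, the effect is as follows.

- Every $W_k$ with $k\ne j$ changes by $O(1/(N\varepsilon))=o(1)$, for every observer.
- By (3.1) and (4.1), $U_j$ is locally holomorphic in $\lambda_j$ up to a term with bounded gradient. By Lemma 5.1 the derivative of its holomorphic part is $N(2\partial_\lambda u(\lambda_j,a_j)+o(1))$, and $u(\lambda_j,a_j)\to0$. Thus $W_j$ changes by $z+o(1)$.
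- For another observer, with function $u'$, separation gives $(u'-u)(\lambda_p)\ne0$. For that observer $h_j$ is of order $N$, and it changes by $O(1)$.

The modified configurations stay in some $\Omega_{L'}$. They converge to $(\omega\setminus p)\cup(p+z)$ and to $\zeta$, and these limits are stable. By Lemma 3.2, the modified configurations have $H_\varepsilon(A)>0$ for all nonempty $A$ once $N$ is large. By (5.1), the sets $S_N$ are then still the unique maximizers. Therefore

$$F_j\circ\Theta_j\to F(p+z,\omega\setminus p,\zeta),$$

and Fatou's lemma in (6.4) proves (6.3).

*Step 3: identification.* For a tempered stable $\omega'$ not containing the eigenvalue $\lambda$, put

$$\vartheta(\lambda,s,\omega')=\max_{A\subset\omega'}\Big(-H(A)-2s\sum_{q\in A}s_qG(\lambda,\lambda_q)\Big)\ge0,$$

where $A$ runs over finite sets, including the empty one. The maximum is attained whenever $\omega'\cup p$ is tempered, by Lemma 3.2. The configuration $\omega'\cup p$ is then stable exactly when $h_p>\vartheta$, and in that case $d_p=h_p-\vartheta$.

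Consider the measure $\mathcal C(F)=\mathbb E\sum_pF(p,\omega\setminus p,\zeta)$ in the coordinates $(\lambda,s,\omega',\zeta;d,\phi)$. Inequality (6.3), applied with $z$ and with $-z$, shows that $\mathcal C$ is invariant under translations of $(d,\phi)$ within $\{d>0\}$. Since $\mathcal C\{d\le1\}<\infty$,

$$\mathcal C=\mathcal K(d\lambda,ds,d\omega',d\zeta)\otimes\operatorname{Leb}_{(0,\infty)}\otimes\frac{d\phi}{2\pi}$$

for a finite measure $\mathcal K$.

Let $F_0$ be a bounded function of $(\omega_{<R_0},\zeta)$. Removing a point affects $F_0$ only if that point has $h<R_0$. Hence, as $R\to\infty$,

$$R\int\chi(\lambda)\,\mathbf 1_{\{s\}}\,F_0\,d\mathcal K=\mathbb E\big[\mathcal N_R'\,F_0(\omega,\zeta)\big]+O(1).$$

Divide by $R$ and use (6.2). We find that $\mathcal K$ is the product of $n$, the counting measure on signs, and the law of $(\omega,\zeta)$. By admissibility, $\omega\cup p$ is tempered for $\Lambda$-almost every $p$. Returning to the coordinate $h=d+\vartheta$ therefore gives (3.6). □

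**Proof of Theorems 2.4 and 2.7.** By Lemma 3.1, $\psi_N(x_N+\cdot\,,t_N+\cdot)=\Psi[\omega^{S_N}]$. By (5.10) and (5.11), $\omega^{S_N}$ has the same limit as $\omega_N$, and the least $L$ with $\omega^{S_N}\in\Omega_L$ is tight. Proposition 6.1, Lemma 3.3 and Theorem 2.1 now give joint convergence of the fields in $C^\infty(\mathbb R^2)$ at regular, separated points.

Lemma 4.3 verifies these hypotheses for trains, and the proof of Proposition 2.3 identifies $n$ with (2.7). Stationarity follows because adding constants to $x_N$ and $t_N$ does not change the limit.

For Theorem 2.7 we use Lemma 4.4. The equation in that theorem is (4.2) with $\sigma_*=\mathbf 1\{u>0\}$. Any solution satisfies the optimality conditions, so the solution is unique. □

**Proof of Corollary 2.5.** For bounded $F$, the first two moments of the integral converge by Theorem 2.4 and dominated convergence. The limiting variance is zero by independence.

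Let $M_N(x)=2\max_SE(S)$, computed for the observer at $(x,NT)$. By Lemma 5.1, $N^{-2}M_N(NX)\to2\max\mathcal E$ on $\mathcal G_N$, locally uniformly in $X$. With $Q$ as in Section 4 we have $\partial_X\max\mathcal E=-2\int\eta\,Q\,d^2\lambda$, so

$$\partial_X^2\,(2\max\mathcal E)=4\int\eta f\,d^2\lambda=:\mathcal M(X).$$

For the observer at $(NX,NT)$, (3.2) gives, on $\mathcal G_N^*$,

$$\log\tau_0[\omega^\emptyset](0,0)=M_N(NX)+\log\tau_0[\omega^{S_N}](0,0)+O(N\log^2N).$$

The middle term on the right is tight. So $N^{-2}\log\tau_0[\omega^\emptyset](0,0)$ converges in probability to $2\max\mathcal E$, for each $X$. By (3.3) these functions of $X$ are convex, with second derivative $|\psi_N(NX,NT)|^2$. Hence this derivative converges vaguely to $\mathcal M$, in probability.

It remains to show that $\mathbb E|\Psi_n(0,0)|^2=\mathcal M(X)$. Put

$$\Phi(\omega;x)=2\max_A\Big(2x\sum_{p\in A}s_p\eta_p-H(A)\Big),$$

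using $H_\varepsilon$ at finite $N$. By (5.1),

$$M_N(x_N+1)-2M_N(x_N)+M_N(x_N-1)=\Phi(\omega_N;1)+\Phi(\omega_N;-1).$$

By Lemma 3.2 this is at most $CL^4$ on $\Omega_L$. By (5.10), its expectation on $\mathcal G_N$ converges to $\mathbb E[\Phi(\omega;1)+\Phi(\omega;-1)]$ whenever $x_N/N\to X$. The convergence is therefore locally uniform in $X$, with a continuous limit. Testing against smooth functions of $X$ identifies this limit with $\mathcal M(X)$.

By (3.2), $\log\tau_0[\omega](x,0)-\Phi(\omega;x)$ is the limit in distribution of $\log\tau_0[\omega^{S_N}](0,0)$ computed for the observer at $x_N+x$. Its law thus does not depend on $x$, and it is integrable by the proof of Theorem 2.1. Taking the second difference at $x=-1,0,1$ and using (3.3), we obtain

$$\mathbb E\int_{-1}^1(1-|x|)\,|\Psi_n(x,0)|^2\,dx=\mathcal M(X).$$

Stationarity completes the proof. □

## 7. The infinite train: proof of Theorem 2.6

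Let $S_0=\{j>0\}$, and let $S\subset\mathbb Z$ differ from $S_0$ by a finite set. For a truncation containing $j$ and $S\triangle S_0$, formulas (2.2) and (3.1) give

$$e^{U_j}=e^{i\varphi_j-2i\lambda_jx_j+\theta(\lambda_j;x_0,t_0)}\prod_{k\ne j}b(\lambda_j,\lambda_k)^{2(\mathbf 1\{k\in S\}-\mathbf 1\{k>j\})} . \tag{7.1}$$

The product is finite and does not depend on the truncation. So (7.1) defines an infinite configuration.

Take first $S=S_0$ and $(x_0,t_0)=(0,0)$, and put $g=\eta-Gf$. Given $\lambda_j$, the variables $G(\lambda_j,\lambda_k)$ are i.i.d. with a uniformly bounded exponential moment. By Chernoff's bound and the Borel–Cantelli lemma, almost surely

$$\operatorname{Re}U_j=2\ell j\,\big(g(\lambda_j)+o(1)\big)\quad(|j|\to\infty),\qquad|\lambda_j-\lambda_k|\ge c'(|j|+|k|)^{-3}\quad(j\ne k), \tag{7.2}$$

for a random $c'>0$. The configuration is therefore tempered after changing finitely many negative values of $h_j$. Such a change multiplies the terms $Z_{A,B}$ by bounded factors. By Lemma 3.3, the tau functions of the truncated trains converge locally uniformly on $\mathbb C^2$ to functions $\tau_0^\infty,\tau_{-1}^\infty$.

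Fix a small $T>0$. For large $t$, put $M=\lfloor t/(2T)\rfloor$ and $N=2M+1$, so that $t/N\to T$. The solitons $|j|\le M$ form a subcritical train, with $I=[-\ell,\ell]$ and $f_0=f\,\mathbf 1\{|a|\le\ell/2\}$. By Proposition 2.3, $|a_*(\lambda;0,T)|\le CT<\ell/2$. So (4.6) gives $n=f/(2g)$.

Let $S_N$ be the maximizer for this train and the observer at $(0,t)$, and let $S=S_N\cup\{j>M\}$. By Lemma 5.1, $|S\triangle S_0|\le CTN+o(N)$ on $\mathcal G_N$. Let $\hat\omega_t$ be the infinite configuration (7.1) for $S$ and $(x_0,t_0)=(0,t)$. Its points with $|j|\le M$ are exactly those of $\omega^{S_N}$.

For $|j|>M$, the value of $\operatorname{Re}U_j$ differs from the one in (7.2) by at most

$$Ct+2\sum_{k\in S\triangle S_0}G(\lambda_j,\lambda_k)\le C\sqrt T\,N+o(N)+C\log N\,\log(|j|/c').$$

Here we used (3.4) and (5.2) with $\delta=\sqrt T$ for the eigenvalues at distance at least $\varepsilon$ from $\lambda_j$, and (7.2) for the $O(\log N)$ others. If $T$ is small enough, then with probability tending to one we have $h_j\ge c|j|$ for all $|j|>M$.

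Together with (7.2), this shows that the least $L$ with $\hat\omega_t\in\Omega_L$ is tight, and that $\hat\omega_t$ has the same limit $\mathbb P_n$ as $\omega^{S_N}$. By Lemma 3.3 and Theorem 2.1, $\mathbb P(\tau_0[\hat\omega_t](0,0)>0)\to1$, and $\Psi[\hat\omega_t]$ converges in distribution to $\Psi_n$.

Finally, apply (3.2) with $S_0$ and $S$ to larger and larger truncations. The factor $Z_{A,A}$ does not depend on the truncation. Hence $\tau_m[\hat\omega_t]$ and $\tau_m^\infty(\cdot\,,t+\cdot)$ differ by a positive factor, the same for $m=0$ and $m=-1$. It follows that $\tau_0^\infty\not\equiv0$ almost surely. By Lemma 3.4, the truncated trains converge to the global solution $\psi=2i\tau^\infty_{-1}/\tau_0^\infty$, and $\psi(\cdot\,,t+\cdot)=\Psi[\hat\omega_t]$. □

## Appendix A. The tau functions of an $N$-soliton solution

**Proof of Lemma 3.1.** For $S=\emptyset$, formula (2.5) is Hirota's [19]. We derive it in the present normalization. Write the first row of $\boldsymbol M$ as

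$$\Big(1+\sum_j\frac{\mathsf a_j}{z-\lambda_j},\ \sum_k\frac{\mathsf b_k}{z-\bar\lambda_k}\Big).$$

Let $\mathsf K_{jk}=(\lambda_j-\bar\lambda_k)^{-1}$ and $\mathsf C=\operatorname{diag}(C_j)$, and let $\mathbf 1$ be the vector of ones. Conditions (2.1) give

$$(\boldsymbol I-\overline{\mathsf C}\,\mathsf K^{\top}\mathsf C\,\mathsf K)\,\mathsf b=-\overline{\mathsf C}\,\mathbf 1,\qquad\psi_N=2i\,\mathbf 1^\top\mathsf b .$$

The matrix $i\mathsf K$ is positive definite, so $-\overline{\mathsf C}\mathsf K^\top\mathsf C\mathsf K$ is a product of two positive definite matrices. The determinant of the system is therefore positive.

By the Cauchy–Binet formula and Cauchy's determinant, this determinant is the sum over $|A|=|B|$ of

$$\prod_{j\in A}C_j\prod_{k\in B}(-\overline{C_k})\ \frac{\prod_{j<j'\in A}(\lambda_j-\lambda_{j'})^2\prod_{k<k'\in B}(\bar\lambda_k-\bar\lambda_{k'})^2}{\prod_{j\in A,\,k\in B}(\lambda_j-\bar\lambda_k)^2}. \tag{A.1}$$

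This sum is $\tau_0[\omega^\emptyset]$. Now append a row of ones to $\mathsf K$ and an entry $1$ to the middle factor $\mathsf C$. This is a rank one change, which multiplies the determinant by $1+\mathbf 1^\top\mathsf b$. The new terms in its expansion are the terms (A.1) with $|B|=|A|+1$. Hence $\psi_N=2i\tau_{-1}/\tau_0$.

For general $S$, divide the term (A.1) indexed by $(S\triangle A,S\triangle B)$ by the term indexed by $(S,S)$. The occupation number of an index $j$ in $A$ or $B$ changes by $-s_j$, so the pair factors become those of $Z_{A,B}$. The remaining factor for $j\in A$ is $\hat C_j^{-s_j}$, where

$$\hat C_j=C_j\,\frac{\prod_{k\in S\setminus\{j\}}(\lambda_j-\lambda_k)^2}{\prod_{k\in S}(\lambda_j-\bar\lambda_k)^2}.$$

The factor for $j\in B$ is $(-\overline{\hat C_j})^{-s_j}$. For either sign of $s_j$, these equal $2i\eta_je_j$ and $2i\eta_j\overline{e_j}$. So the quotient is $Z_{A,B}[\omega^S]$. This proves (3.2) and the formula for $\psi_N$. The divisor is the exponential of a real affine function of $(x,t)$, so positivity is preserved, and it suffices to prove (3.3) for $S=\emptyset$.

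The first identity in (3.3) is the Zakharov–Shabat formula for $|\psi_N|^2$ [29]. The conservation laws for mass and momentum give

$$\partial_t^2|\psi_N|^2=\partial_x^2\Big(|\partial_x\psi_N|^2-\tfrac12|\psi_N|^4-\tfrac14\partial_x^2|\psi_N|^2\Big).$$

Thus the two sides of the second identity differ by an affine function of $x$. Both tend to zero as $x\to+\infty$, so they are equal. □
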